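# The rational homotopy groups of diffeomorphism groups of discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge 6$ we determine the rational homotopy groups of $B\mathrm{Diff}_\partial(D^d)$ and of $B\mathrm{Top}(d)$ in all degrees, in terms of Kontsevich's graph complex. Kontsevich's configuration space integrals detect all of graph homology. They miss only one class in each Pontryagin–Weiss degree and, for odd $d$, one in each Farrell–Hsiang degree.

## 1. Introduction

Let $\mathcal G_d$ be Kontsevich's graph complex over $\mathbb Q$ (see §3.1). It is spanned by connected graphs whose vertices have valence at least 3. A graph with $v$ vertices and $e$ edges has degree $(d-1)e-dv$, and the differential contracts edges. The complex is finite-dimensional in each degree. Write $[C]$ for $1$ if the condition $C$ holds and for $0$ otherwise.

**Theorem A.** *For all $d\ge 6$ and $k\ge1$,*
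$$\dim \pi_k(B\mathrm{Diff}_\partial(D^d))\otimes\mathbb Q=\dim H^k(\mathcal G_d)+[\,k\ge d-1,\ 4\mid k+d+1\,]+[\,d\text{ odd},\ 4\mid k\,].$$

Since $B\mathrm{Diff}_\partial(D^d)$ is a loop space, this determines its rational homotopy type and its rational cohomology ring.

Let $\mathfrak B_d$ be the base point component of the moduli space $B\mathrm{Diff}^{\rm fr}_\partial(D^d)$ of framed discs. Kontsevich [Ko] defined characteristic classes $H^k(\mathcal G_d)\to H^k(\mathfrak B_d;\mathbb R)$. We deduce Theorem A from a more precise statement.

**Theorem B.** *For $d\ge6$ and $k\ge2$, evaluation of Kontsevich's classes gives a surjection*
$$\pi_k(\mathfrak B_d)\otimes\mathbb R\longrightarrow \mathrm{Hom}(H^k(\mathcal G_d),\mathbb R)$$
*whose kernel has dimension $[\,4\mid k+d+1\,]+[\,d\text{ odd},\ 4\mid k\,]$.*

**Corollary C.** *For $d\ge6$ and $j\ge2$, the dimension of $\pi_j(B\mathrm{Top}(d))\otimes\mathbb Q$ is*
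$$[\,4\mid j\,]+[\,d\text{ even},\ j=d\,]+[\,d\text{ odd},\ j-d\in\{5,9,13,\dots\}\,]+\dim H^{j-d-1}(\mathcal G_d).$$

For even $d$, the theorem of Chan–Galatius–Payne [CGP] identifies the graph term with the top-weight cohomology of the moduli spaces of curves:
$$H^k(\mathcal G_d)\cong\bigoplus_{\ell\ge2}\mathrm{Gr}^W_{6\ell-6}H^{k-(\ell-1)(d-6)}(\mathcal M_\ell;\mathbb Q).$$
By [Wi] and [Br], it follows that the rank of $\pi_{\ell(d-2)-d}B\mathrm{Diff}_\partial(D^d)$ grows at least exponentially in $\ell$ for each even $d\ge 6$.

### Previous results

- Farrell and Hsiang [FH] computed these groups in the pseudoisotopy stable range, roughly $k\le d/3$.
- Weiss [We] found classes beyond that range which are detected by Pontryagin classes. Krannich and Kupers [KK] proved that $\mathrm{Top}(d)\to\mathrm{Top}$ has a rational section for $d\ge6$.
- For even $d\geq 6$, Kupers and Randal-Williams [KRW4] computed the groups for $k\le 2d-10$, and outside certain bands which eventually cover all degrees. Their study of framings of $W_{g,1}$ [KRW3] arose from this problem.
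- For odd $d$, Krannich and Randal-Williams [KrRW] computed the groups up to degree about $3d/2$.
- Watanabe [Wa] realised the trivalent part of graph homology. Botvinnik and Watanabe [BW] construct chains from graphs of excess at most $\mu$ when $d$ is even and large compared with $\mu$, and announce the corresponding injectivity theorem.

Graph homology has been expected to account for what remains; see the survey [RW]. Theorems A and B prove both the lower and the upper bound, in every degree and every dimension $d\ge6$. We obtain nothing for $d=4,5$.

### Method

For $d=2n$, configuration space integrals map an algebra of graphs with legs to the forms on the framed Torelli space of $W_{g,1}$. This map is a quasi-isomorphism for large $g$. We make it natural under boundary connected sum, and then use multiple disjunction to descend from large genus to genus zero.

For $d=2n+1$, we integrate over handlebodies with a cylindrical end. Vertices escaping along the end contribute a twisted differential. The resulting complex is acyclic, as is the stable moduli space of framed handlebodies, and comparing the two computes the fibre.

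The use of $W_{g,1}$ and of handlebodies to study discs comes from [We], [KRW4] and [KrRW]. The graph algebras with legs come from [CW] and [FNW], and the algebraic calculation in Proposition 4.2 is a version of one in [FNW]. The degree argument in Lemma 3.3 is modelled on [KT]. The odd-dimensional case uses a theorem from the preprint [LF]; the even-dimensional case does not.

## 2. Conventions and inputs

Throughout, $n\ge3$ and $d\in\{2n,2n+1\}$. Coefficients are real unless stated otherwise, and the Koszul sign rule is in force. Base spaces are simplicial sets. Smooth bundles over them, and differential forms $\Omega(-)$, are compatible families over the simplices.

A statement holds *stably* if it holds for all sufficiently large $g$, once a finite range of degrees and a bound on the tensor degree of the coefficients have been fixed. We use the fundamental theorems of invariant theory in the following form: stably, the invariant tensors of the groups below have a basis given by the complete contractions.

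Let $W_{g,1}=D^{2n}\#(S^n\times S^n)^{\#g}$ and $H=H^n(W_{g,1})$. Let $X_g$ be any component of $B\mathrm{Diff}^{\rm fr}_\partial(W_{g,1})$. Let $G_g$ be the image of $\pi_1X_g$ in $\mathrm{Aut}(H)$, and let $T_g\to X_g$ be the corresponding $G_g$-cover.

On the universal bundle over $X_g$, let $a$ be a closed $H^\vee$-valued $n$-form which vanishes near the boundary and restricts to the tautological class on each fibre. Its class is unique. For a finite set $R$, put
$$\kappa_R=\int_{\rm fibre}a^{\otimes R}\in\Omega^{n|R|-2n}(X_g;(H^\vee)^{\otimes R}).$$

We use five results.

**(K1)** ([KRW1, §3] and [KRW4, §4], based on [GRW].) Stably, $H^*(X_g;(H^\vee)^{\otimes S})$ has a basis consisting of the products $\prod_R\kappa_R$, one for each partition of $S$ into parts $R$ of size at least 2.

**(K2)** ([KRW2, §8], [KRW3], [KRW4, §4].) The group $G_g$ has finite index in $\mathrm O_{g,g}(\mathbb Z)$ for even $n$, and in $\mathrm{Sp}_{2g}(\mathbb Z)$ for odd $n$. For large $g$, the space $T_g$ is nilpotent of finite type and $H^q(T_g)$ is an algebraic representation of $G_g$. Its irreducible summands occur in tensor powers of $H$ whose degree is bounded in terms of $q$.

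**(B)** (Borel [Bo].) Let $G$ have finite index in $\mathrm O_{g,g}(\mathbb Z)$, $\mathrm{Sp}_{2g}(\mathbb Z)$ or $\mathrm{GL}_g(\mathbb Z)$. Let $N$ be a subquotient of a finite sum of tensor products of the defining representation and its dual. Stably $H^*(G;N)=H^*(G)\otimes N^G$.

In the first two cases $H^*(G)$ is stably polynomial on classes $x_j$ of degrees $4,8,\dots$ and $2,6,\dots$ respectively. These are pulled back from the classifying space of the real Lie group. In the third case it is exterior on classes of degrees $5,9,\dots$. All these classes are compatible with stabilisation.

**(GK)** (Goodwillie–Klein [GK, Theorem B].) Let $Q_1,\dots,Q_r$, with $r\geq2$, be disjoint compact codimension zero submanifolds of a compact $d$-manifold $M$. Suppose each has handle dimension at most $d-3$ relative to $Q_i\cap\partial M$. Then the cube $S\mapsto\mathrm{Emb}_\partial(\bigsqcup_{i\in S}Q_i,M)$ is $(3-d+r)$-cartesian. By isotopy extension, the total homotopy fibre of the cube
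$$S\longmapsto\mathrm{Diff}_\partial\Big(M\setminus\bigcup_{i\notin S}Q_i\Big)$$
is therefore $(r-d)$-connected.

For the last input let $V_g=\natural^g(S^n\times D^{n+1})$, with boundary $W_{g,1}\cup D^{2n}$. A *triad framing* is a framing of $V_g$ which along $W_{g,1}$ consists of a framing of $W_{g,1}$ and the normal vector.

**(LF)** (Lobo Fernandes [LF, Theorem B], extending [BP].) Let $K$ be an $n$-connected space. Consider the moduli spaces of the manifolds $V_g$ with a triad framing and a map to $K$, with everything fixed on $D^{2n}$. Their colimit under boundary connected sum with $V_1$ is acyclic.

To obtain this statement, apply the cited theorem to the pair $(K,K)$ with trivial bundles. The structure maps are strongly $n$-connected. The theorem gives the homology of the infinite loop space of the cofibre of the equivalence $\Sigma^{-1}\Sigma^{-2n}K_+\to\Sigma^{-2n-1}K_+$, and this cofibre is contractible.

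We also need a form of Zeeman's comparison theorem.

**Lemma 2.1.** *Let $F\to Y\to B$ be a fibration with $B$ connected. Let $\mathcal K$ be a non-negatively graded local system of finite type on $B$. Suppose that $\Omega(B;\mathcal K)$ has a differential $\nabla+\sum_{p\ge0} D_p$, with $D_p\in\Omega^p(B;\mathrm{End}\,\mathcal K)$, and let $f:\Omega(B;\mathcal K)\to\Omega(Y)$ be an $\Omega(B)$-linear chain map. Let $\mathcal T$ be a family of finite-dimensional local systems such that:*

1. *every non-zero $\pi_1B$-subquotient $N$ of $H^{\le q}(F)$ or of $H^{\le q+1}(\mathcal K,D_0)$ has $(N\otimes R)^{\pi_1B}\ne0$ for some $R\in\mathcal T$;*
2. *with coefficients in any $R\in\mathcal T$, the map $f$ is a cohomology isomorphism in degrees $\le q+1$.*

*Then $H^*(\mathcal K,D_0)\to H^*(F)$ is an isomorphism in degrees $\le q$.*

*Proof.* Let $N^*$ be the cohomology of the cone of the map on fibres. Filtering by the skeleta of $B$ gives a spectral sequence from $H^*(B;N^*\otimes R)$ to the cohomology of the cone of $f$ with coefficients in $R$. Suppose $j\le q$ is minimal with $N^j\neq0$. Then $H^0(B;N^j\otimes R)$ survives, so it vanishes by (2). But $N^j$ has a non-zero submodule of the kind considered in (1), a contradiction. ∎

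## 3. Graphs and integrals

### 3.1 Graphs

Let $U$ be a finite set and $V$ a finite-dimensional vector space. Consider the free graded-commutative algebra on

- elements $e_{uv}=(-1)^de_{vu}$ of degree $d-1$, for $u,v\in U$, and
- a copy $V^{(u)}$ of $V$ in degree $n$, for each $u\in U$.

A monomial is a graph with vertex set $U$, edges $e_{uv}$, and legs labelled by $V$. It is *admissible* if every vertex has valence at least 3, counting legs.

Tensor the span of the admissible monomials with the orientation line of $(\mathbb R^d)^U$, placed in degree $-d|U|$. Take coinvariants for the permutations of $U$, and sum over $|U|\ge0$. Call the result $C_d(V)$. Under disjoint union it is the free graded-commutative algebra on the connected graphs.

The differential $\delta$ contracts edges. For each pair $u\ne v$ it applies $\partial/\partial e_{uv}$ and then identifies $u$ with $v$. Its sign is given by the boundary orientation of the face on which these two points collide.

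The complex $\mathcal G_d$ is the connected part of $C_d(0)$, which is defined over $\mathbb Q$. For odd $d$, loops $e_{uu}$ vanish. For even $d$, the graphs with a loop span an acyclic summand of $\mathcal G_d$ [Wi, §3], so allowing them changes nothing.

Each half-edge or leg contributes at least $(d-1)/2$ to the degree. Hence an admissible graph has degree at least $(d-3)|U|/2$, and $C_d(V)$ is of finite type. A connected admissible graph with first Betti number $\ell$ and $h$ legs has at most $3(\ell-1)+h$ edges. Its degree is therefore at least
$$(\ell-1)(d-3)+h(n-1).\tag{3.1}$$

### 3.2 Propagators

Let $E\to B$ be a bundle of framed $d$-manifolds without boundary. Let $E[U]$ be the fibrewise Fulton–MacPherson configuration space, with nothing added at infinity. The framing gives $\partial E[2]=E\times S^{d-1}$. Fix a $(d-1)$-form $\alpha$ on $S^{d-1}$ of integral 1, on which the antipodal map acts by $(-1)^d$.

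Let $\Delta$ be a closed $d$-form on $E\times_BE$. A *propagator for $\Delta$* is a $(d-1)$-form $P$ on $E[2]$ with
$$dP=\Delta,\qquad P(y,x)=(-1)^dP(x,y),\qquad P|_{\partial E[2]}=\alpha+\eta,$$
where $\eta$ is pulled back from $E$. For odd $d$, symmetry forces $\eta=0$.

Suppose also that closed $n$-forms $a(h)$ on $E$ are given, linearly in $h\in V$. We allow $V$ to be a local system on $B$. A graph $\Gamma$ then defines a form $\omega_\Gamma$ on $E[U]$ by
$$e_{uv}\mapsto P(x_u,x_v),\qquad e_{uu}\mapsto\eta(x_u),\qquad h^{(u)}\mapsto a(h)(x_u).$$
Write $\Phi(\Gamma)$ for its fibre integral, when this is defined.

**Lemma 3.1** (Kontsevich). *In Stokes' formula for $d\Phi(\Gamma)$, the collision faces contribute $\Phi(\delta\Gamma)$.*

*Proof.* The face on which $A\subset U$ collides is the product of $E[U/A]$ with the compactified space of configurations of $A$ in $\mathbb R^d$ modulo translation and scaling. The second factor has dimension $d|A|-d-1$. After expanding the factors $\alpha+\eta$, we integrate over it products of copies of $\alpha$ indexed by loopless graphs on $A$.

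For $|A|=2$ the integral is 1 for a single edge and 0 otherwise, which gives $\delta$. For $|A|\ge3$ it vanishes:

- If a vertex has valence at most 1, the form is pulled back from a space of smaller dimension.
- If $u$ is bivalent with distinct neighbours $v,w$, the involution $x_u\mapsto x_v+x_w-x_u$ changes the sign of the integral. If $v=w$, use $\alpha^2=0$.
- Otherwise the degree is at least $3|A|(d-1)/2$, which exceeds the dimension. ∎

**Lemma 3.2.** *Suppose $\Delta(y,x)=(-1)^d\Delta(x,y)$. Let $A\subset E\times_BE$ be a closed symmetric subbundle with $H^{<d}(E_b\times E_b,A_b)=0$. Suppose a propagator is given near $A$ and, compatibly, over a subcomplex $B'\subset B$. Then the only obstruction to extending it is a class in $H^d(E_b\times E_b,A_b)$ for each fibre.*

*Proof.* Consider the forms on $E[2]$ whose restriction to the boundary is pulled back from $E$. By Mayer–Vietoris they compute the cohomology of $E[2]\cup_{\partial E[2]}E=E\times_BE$.

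Using a partition of unity, extend the given form to a form $P'$ with boundary value $\alpha+\eta'$. Then $\Delta-dP'$ is a relative cocycle in this complex. If it equals $dQ$ for a relative cochain $Q$, symmetrising $P'+Q$ gives the extension. By the Serre spectral sequence, the relevant cohomology group is $H^0(B,B';H^d(E_b\times E_b,A_b))$. ∎

### 3.3 Behaviour at infinity

Write $\mathbb R^d=\mathbb R^m\times\mathbb R^{d-m}$ and $x=(x_{\rm h},x_{\rm v})$. We take $m=2$ for even $d$ and $m=1$ for odd $d$.

Choose a smooth map $\Psi:\mathbb R^{d-m}\times\mathbb R^{d-m}\to\mathbb R^{d-m}$ which is antisymmetric, has $|\Psi|\le1$, and has $\langle\Psi(v,w),v-w\rangle>0$ for $v\ne w$. These conditions are convex. We may therefore also require that $\Psi(v,w)=v-w$ near the diagonal, and that $\Psi(v,w)=-w/|w|$ when $|w|\ge|v|+1$.

Take $\alpha$ to be supported where $|x_{\rm h}|<|x_{\rm v}|/2$. Let $P^e$ be the pullback of $\alpha$ along the direction of $(x_{\rm h}-y_{\rm h},\Psi(x_{\rm v},y_{\rm v}))$. This is a closed propagator on $\mathbb R^d$ with two properties.

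- **(P1)** It vanishes where $|x_{\rm h}-y_{\rm h}|\ge1/2$.
- **(P2)** Where $|y_{\rm v}|\ge|x_{\rm v}|+1$, it is pulled back along $(x,y)\mapsto(x_{\rm h},y)$.

Suppose an open subset of $\mathbb R^d$ carries another positive framing. The two versions of $\alpha$ on its sphere bundle differ by an exact form plus a closed form pulled back from the base. So we can *correct* $P^e$ to a propagator for the new framing, by adding an exact form supported arbitrarily near the diagonal.

Let $c:E\to\mathbb R^d$ be proper on each fibre, and let $Z\subset\{|x_{\rm v}|\le1\}$ be closed. We call the data *standard outside $Z$* if the following hold.

- **(S1)** Outside $c^{-1}(Z)$ the bundle is trivial, and the framing, $c$ and $a$ are pulled back from the fibre.
- **(S2)** Near each pair $(x,y)$ with $\mathrm{dist}(cx,Z)\ge1$, we have $P=(c\times c)^*P^e$ if $|cx-cy|>1/2$, and $P$ is pulled back from the fibre if $|cx-cy|<1$.

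These conditions persist when $Z$ is enlarged.

**Lemma 3.3.** *Suppose the data are standard outside $Z$ and $\Gamma$ is admissible.*

*(a) The form $\omega_\Gamma$ vanishes where some vertex has $|c(x_u)_{\rm v}|>|U|+3$.*

*(b) If $\Gamma$ is connected, $\omega_\Gamma$ vanishes where some $c(x_u)_{\rm h}$ is at distance more than $|U|+1$ from the projection of $Z$ to $\mathbb R^m$.*

*Proof.* (a) There is $s\ge2$ such that no vertex has $|c(x_u)_{\rm v}|\in[s,s+1]$ and the set $O$ of vertices beyond this interval is non-empty. Let $j$ be the number of edges leaving $O$. By (P2), the factor of $\omega_\Gamma$ coming from the edges and legs meeting $O$ is locally pulled back from a manifold of dimension $d|O|+mj$. Since $d-1-m\ge(d-1)/2$, its degree is at least $3|O|(d-1)/2+mj$. This exceeds the dimension, so the factor is zero.

(b) By (P1) and connectedness, at such a point of the support every vertex is at distance more than 1 from $Z$. There $\omega_\Gamma$ is pulled back from the fibre, and its degree exceeds $d|U|$. ∎

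## 4. Even dimensions

In this section $d=2n$. Let $\sum\omega^{ij}h_i\otimes h_j\in H\otimes H$ be the inverse of the intersection form, with an overall sign fixed below. Put $\Delta_{uv}=\sum\omega^{ij}h_i^{(u)}h_j^{(v)}$.

Let $\mathcal C(H)$ be the algebra $C_{2n}(H)$ with differential $\delta+\mathrm{cut}$, where $\mathrm{cut}$ is the derivation $e_{uv}\mapsto\Delta_{uv}$. Let $\mathcal C_N(H)$ be the differential subalgebra generated by the connected graphs with at most $N$ vertices. It agrees with $\mathcal C(H)$ in degrees $\le N$.

### 4.1 Integrals compatible with connected sum

Fix $r$, $N$ and $g$. Choose points $p_1,\dots,p_r$ equally spaced on a circle about $0$ in $\mathbb R^2$. For $S\subset[r]=\{1,\dots,r\}$, let $K_S$ be the convex hull of $0$ and the points $p_s$ with $s\in S$. Take the circle so large that $\mathrm{dist}(p_t,K_S)>N+3$ whenever $t\notin S$. Let $Z_S\subset\mathbb R^d$ be the closed 1-neighbourhood of $K_S$.

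Form $M$ from $\mathbb R^d$ by taking connected sum with $(S^n\times S^n)^{\#g}$ inside the ball of radius $1/10$ about each $p_t$. Fix a positive framing of $M$. Let $c_0:M\to\mathbb R^d$ be the identity outside these balls and map each summand into its ball.

Then $W_S=c_0^{-1}(\mathrm{int}\,Z_S)$ is the interior of a copy of $W_{|S|g,1}$. Its middle cohomology is $H_S=\bigoplus_{s\in S}H_s$. Let $X_S$ be the component of the chosen framing in the compactly supported framed moduli space of $W_S$, and let $T_S$ be its Torelli cover. These form cubes of spaces, and $T_\varnothing\simeq\mathfrak B_d$. We replace $X_\bullet$ by an equivalent cube of inclusions with $X_S\cap X_{S'}=X_{S\cap S'}$.

**Proposition 4.1.** *There are equivariant maps of differential graded algebras $\Phi_S:\mathcal C_N(H_S)\to\Omega(T_S)$. They send the one-vertex graphs without edges to the forms $\kappa$. For $S'\subset S$ they commute with restriction to $T_{S'}$ and with the projection $H_S\to H_{S'}$.*

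*Proof.* We first choose reference data on $M$. Represent $H_t$ by closed forms $a(h)$ supported in the $t$-th summand. Put $\Delta(x,y)=\sum\omega^{ij}a(h_i)(x)\,a(h_j)(y)$, using all of $H_{[r]}$.

Consider the pairs which do not both lie over the $1/5$-ball about a single $p_t$. On these, let $P_0$ be $(c_0\times c_0)^*P^e$, corrected near the diagonal for the framing. Extend $P_0$ over the remaining pairs by Lemma 3.2.

For each ball, with preimage $W$, the obstruction lies in
$$H^d_c(W\times W)\cong H^d(W\times W)=H_t\otimes H_t,$$
and the lower groups $H^*_c(W\times W)$ vanish. By Stokes' theorem, $dP'$ represents the diagonal class in $H^d(W\times W)$, up to a universal sign. We fix the sign of $\omega$ so that $\Delta$ represents the same class. The obstruction then vanishes.

Now consider the universal $M$-bundle over $X_{[r]}$. By induction on $S$, we construct $c$, $a$ and $P$ over $X_S$, standard outside $Z_S$, extending the data over $\bigcup_{S'\subsetneq S}X_{S'}$.

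- The map $c$ agrees with $c_0$ outside $W_S$ and sends $W_S$ into $\mathrm{int}\,Z_S$. It exists because $Z_S$ is convex.
- On $H_t$ with $t\notin S$, the form $a$ is the reference form. On $H_S$ it is a representative of the tautological class, supported in $W_S$, which extends the given one.
- Define $\Delta$ by the same formula as before. Near the pairs in (S2), prescribe $P$ to be $(c\times c)^*P^e$ or $P_0$, as appropriate. Then extend it by Lemma 3.2. The obstruction lies in $H_S\otimes H_S$ and vanishes as above.

By Lemma 3.3 the forms $\omega_\Gamma$ have fibrewise compact support. We have $d\omega_\Gamma=\omega_{\mathrm{cut}\,\Gamma}$. So Stokes' theorem, Fubini's theorem and Lemma 3.1 show that $\Phi:\mathcal C(H_{[r]})\to\Omega(T_{[r]})$ is a map of differential graded algebras.

Let $\Gamma$ be connected, with at most $N$ vertices and with a leg in $H_t$ for some $t\notin S$. The vertex carrying this leg must lie in the $t$-th summand. By Lemma 3.3(b), $\Phi(\Gamma)$ vanishes identically on $T_S$. Hence $\Phi$ induces the maps $\Phi_S$. ∎

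### 4.2 Large genus

By (K1), the Borel classes $x_j$ are stably exact on $X_g$. Write $x_j=d\sigma_j$ there. The $\sigma_j$ restrict to classes on $T_g$, the homotopy fibre of $X_g\to BG_g$. There is one in each positive degree congruent to $2n-1$ modulo 4.

**Proposition 4.2.** *Let $\Phi:\mathcal C_N(H)\to\Omega(T_g)$ be an equivariant map of differential graded algebras which sends the one-vertex graphs without edges to the forms $\kappa$. Then*
$$H^*(\mathcal C_N(H))\otimes\Lambda(\sigma_j)\longrightarrow H^*(T_g)$$
*is an isomorphism in any given range of degrees, once $N$ and $g$ are large.*

Such a map exists for every framing, by Proposition 4.1 with $r=1$.

*Proof.* In the given range we may ignore $N$. We first compute the stable cohomology of $[\mathcal C(H)\otimes(H^\vee)^{\otimes S}]^{G_g}$ for a finite set $S$.

For a fixed vertex set $U$, the invariants have a basis of monomials in four kinds of element: the edges $e_{uv}$, the elements $\Delta_{uv}$, the contractions $\iota_{us}$ of a leg at $u$ with a slot $s\in S$, and the pairings between two slots. Each slot is used once, and each vertex has valence at least 3.

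Filter by the number of vertices. The associated graded differential is the Koszul differential $e_{uv}\mapsto\Delta_{uv}$, which preserves valences. Its cohomology is spanned by the monomials containing no $e_{uv}$ and no $\Delta_{uv}$, and these are cocycles for the whole differential.

After taking coinvariants for permutations of the vertices, these monomials correspond to the partitions of $S$ into parts of size at least 2. The map $\Phi$ sends them to the basis in (K1).

Now consider the $\Omega(BG_g)$-linear map
$$\Omega(BG_g;\mathcal C(H))\otimes\Lambda(\sigma_j)\longrightarrow\Omega(X_g),\qquad d\sigma_j=x_j.$$
Take coefficients in $(H^\vee)^{\otimes S}$. By (B), the source is stably quasi-isomorphic to the complex of invariants just computed. So the map is stably a quasi-isomorphism. By (K2), tensor powers of bounded degree satisfy hypothesis (1) of Lemma 2.1, and that lemma gives the result. ∎

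### 4.3 Descent to genus zero

**Proposition 4.3.** *For $k\ge2$, evaluating the classes $\Phi_\varnothing(\gamma)$ and $\sigma_j$ identifies $\pi_k(\mathfrak B_{2n})\otimes\mathbb R$ with the real dual of $H^k(\mathcal G_{2n})\oplus\langle\sigma_j:\deg\sigma_j=k\rangle$.*

*Proof.* Take $r=k+d$. Then take $N$ and $g$ so large that Proposition 4.2 applies to every $T_S$ with $S\ne\varnothing$ in degrees $\le k+r+2$. Represent the $\sigma_j$ in this range by closed forms on $T_{[r]}$, and restrict them to each $T_S$.

The algebra $\mathcal C_N(H_S)\otimes\Lambda(\sigma_j)$ is free, and its differential is linear plus quadratic. It is therefore the Chevalley–Eilenberg algebra of a differential graded Lie algebra $\mathfrak g_S$ of finite type. This Lie algebra is positively graded, apart from a possible central summand in degree 0.

Proposition 4.1 gives a map of pointed cubes from $T_S$ to the Sullivan realisations $\mathrm{MC}_\bullet(\mathfrak g_S)$. The loop space of $\mathrm{MC}_\bullet(\mathfrak g_S)$ is naturally equivalent to the simplicial vector space of 0-cycles in $\mathfrak g_S\otimes\Omega(\Delta^\bullet)$ [Be]. Thus $\Omega T_\bullet$ maps to a cube of simplicial vector spaces with homotopy groups $H_*(\mathfrak g_\bullet)$.

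For $S\neq\varnothing$ the space $T_S$ is nilpotent of finite type. By Proposition 4.2 and Sullivan's theory, the map $\pi_i(\Omega T_S)\otimes\mathbb R\to H_i(\mathfrak g_S)$ is an isomorphism for $1\le i\le k+r-1$. The homotopy limit over non-empty $S$ is an iterated homotopy pullback. By the five lemma, the map between the two homotopy limits is an isomorphism on $\pi_{k-1}$, after tensoring the source with $\mathbb R$.

It remains to show that both cubes have $(k-1)$-connected total fibre. Their initial vertices then have the same $\pi_{k-1}$ as these homotopy limits.

*The cube $\Omega T_\bullet$.* Up to isotopy equivalence, $W_S$ is the complement in $W_{[r]}$ of the boundary summands $Q_t\cong W_{g,1}$ with $t\notin S$. These have relative handle dimension $n\le d-3$, so (GK) applies to the diffeomorphism groups.

The cube of spaces of framings is cartesian. Indeed, it is the fibre of a map from a constant cube to the cube of products, over $t\notin S$, of the spaces of framings of $Q_t$. Passing to Torelli covers does not change the total fibre of the looped cube. So this total fibre is $(r-d)$-connected.

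*The cube $\mathfrak g_\bullet$.* Its total cofibre is dual, up to a shift by one, to the span of the connected graphs having a leg in every $H_t$. By (3.1) these graphs have degree at least $r(n-1)-d+3$. The total fibre is the $r$-fold desuspension of the total cofibre. It therefore lies in degrees at least $r(n-2)-d+2>k$. ∎

## 5. Moduli spaces of handlebodies

In this section and the next, $d=2n+1$.

Let $Y_g$ be the component of the moduli space of triad-framed $V_g$ obtained by stabilising the standard half-disc. Restriction to $W_{g,1}$ gives a map $Y_g\to X_g$. Let $B_g\to X_g$ be the covering corresponding to the image of $\pi_1Y_g$. We obtain fibrations
$$F_g\longrightarrow Y_g\longrightarrow B_g,$$
compatible with stabilisation. Here $F_g$ is a component of $B\mathrm{Diff}^{\rm fr}_\partial(V_g)$, and $F_0\simeq\mathfrak B_d$.

The subspace $L=H^n(V_g)\subset H$ is Lagrangian, and $H/L=L^\vee$. Its stabiliser in the isometry group of $H$ is an extension of $\mathrm{GL}(L)$ by a vector group $\mathfrak n\subset L\otimes L$. Let $\Pi_g$ be the image of $\pi_1Y_g$ in this stabiliser.

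Up to isotopy, an orientation-preserving embedding $V_k\to V_g$ is the same as a normally framed link of $k$ oriented $n$-spheres in $V_g$. The connecting arcs are unique up to isotopy, and twists about them are undone by rotating the summands.

**Lemma 5.1.** *The group $\Pi_g$ has finite index in the integral points of the stabiliser of $L$.*

*Proof.* By the $h$-cobordism theorem, an embedding $V_g\to V_g$ which is an isomorphism on homology is isotopic to a diffeomorphism. We may take this diffeomorphism to fix $D^{2n}$. This realises all of $\mathrm{GL}_g(\mathbb Z)$.

Adding a meridian of one core to another core realises the off-diagonal generators of $\mathfrak n(\mathbb Z)$. Diagonal generators exist only for odd $n$. Twice such a generator is realised by changing a normal framing by an element of Euler number 2. So unframed diffeomorphisms realise a subgroup of finite index.

It now suffices to show that the diffeomorphisms acting trivially on $H$ have finitely many orbits on the homotopy classes of triad framings. Triad framings map to framings of $V_g$ with finite fibres, because $\pi_1\mathrm{Map}_\partial(W_{g,1},S^{2n})$ is finite. The framings of $V_g$ form a torsor over $\mathrm{Hom}(H_n(V_g;\mathbb Z),\pi_n\mathrm{SO})$.

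Twisting a core by an element of $\pi_n\mathrm{SO}(n)$ acts trivially on $H$, and changes the framing by the image of that element in $\pi_n\mathrm{SO}$. The image of $\pi_n\mathrm{SO}(n)$ has finite index, by Levine's theorem; see [KRW3, §3]. ∎

### 5.1 The fibre is polynomial

Write $\mathbb S_\lambda$ for the Schur functor of a partition $\lambda$.

**Lemma 5.2.** *Fix $q\ge1$, and regard $\mathcal U(V)=\pi_q(B\mathrm{Diff}_\partial(V))\otimes\mathbb R$ as a functor on the handlebodies $V_g$ and isotopy classes of orientation-preserving embeddings. It has a finite filtration in which each quotient is a sum of copies of a functor $\mathbb S_\lambda(H_n(V))$.*

*Proof.* Let $\epsilon_i:V_g\to V_g$ replace the $i$-th core by a small, trivially framed, unlinked unknot. The $\epsilon_i$ are commuting idempotents. Say that a functor has *degree $\le k$* if every product of $k+1$ distinct operators $1-\epsilon_i$ is zero.

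*Step 1: $\mathcal U$ has finite degree.* Attach handles $Q_1,\dots,Q_r$ cancelling $r$ of the cores of $V$. The idempotents split the homotopy groups of the cube $S\mapsto\mathrm{Diff}_\partial(V\cup\bigcup_{i\in S}Q_i)$. Hence $\pi_{q-1}$ of its total fibre is the image of $\prod_{i=1}^r(1-\epsilon_i)$. The $Q_i$ have relative handle dimension $n$, so by (GK) this image is zero for $r\ge q+d$.

We now prove the conclusion for every functor $\mathcal U$ of degree $\le k$, by induction on $k$. Let $Z$ be the image of $\prod_{i=1}^k(1-\epsilon_i)$ on $\mathcal U(V_k)$. Let $\mathcal U'$ be the subfunctor spanned by the elements $K_*z$, where $z\in Z$ and $K=(K_1,\dots,K_k)$ is a framed link.

An element in the image of a product of $k$ operators $1-\epsilon_i$ is fixed by all the other $\epsilon_j$, so it comes from $Z$. Thus $\mathcal U/\mathcal U'$ has degree $\le k-1$, and it suffices to treat $\mathcal U'$.

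*Step 2: $K_*z$ is additive in each component under connected sum.* Let $w\in\mathcal U(V_{k+1})$ be the image of $z$ under the embedding whose $i$-th component is the sum of the $i$-th and the last core. Then $w$ is killed by $\epsilon_j$ for $j\ne i,k+1$, and by $\epsilon_i\epsilon_{k+1}$. The degree condition gives $w=\epsilon_iw+\epsilon_{k+1}w$, as required.

*Step 3: the filtration.* Let $\mathcal U'_j$ be spanned by the $K_*z$ for which all but at most $j$ components lie in a ball disjoint from the other components. Fix $z$, and fix $k-j$ components in such a ball. We claim that $K_*z$ modulo $\mathcal U'_{j-1}$ depends only on the homology classes in $V$ of the other $j$ components.

By general position we can change these components one at a time. Homotopic $n$-spheres in a simply connected $(2n+1)$-manifold are isotopic [Ha]. So a homologous replacement of $K_i$ differs from $K_i$ by connected sum with framed unknots and with meridians of the other $j-1$ components.

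By Step 2 it suffices to treat the cases in which $K_i$ is itself such an unknot or such a meridian. An unknot lies in a ball, so it gives an element of $\mathcal U'_{j-1}$. If $K_i$ is a meridian of $K_{i'}$, write $K_{i'}=K'\#K''$, where $K_i\cup K''$ is a Hopf link in a ball disjoint from $K'$. Both resulting terms lie in $\mathcal U'_{j-1}$. This proves the claim.

Therefore $\mathcal U'_j/\mathcal U'_{j-1}$ is a quotient of a sum of copies of $H_n(V)^{\otimes j}$. Every integer matrix is induced by an embedding, and integer matrices are Zariski dense. By Schur–Weyl duality, such a quotient is a sum of Schur functors. ∎

Consider a sequence of $\pi_1Y_g$-modules with equivariant stabilisation maps. Call it *polynomial* if, for large $g$, it has a finite filtration compatible with stabilisation in which each quotient is a sum of copies of a sequence $\mathbb S_\lambda(H_n(V_g))$.

**Corollary 5.3.** *The sequence $H_q(F_g)$ is polynomial. For large $g$, the kernel and cokernel of $H_q(F_0)\to H_q(F_g)$ have no trivial composition factor.*

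*Proof.* Use the long exact sequence relating $\pi_*F_g$ to $\pi_*B\mathrm{Diff}_\partial(V_g)$ and $\pi_*\mathrm{Map}_\partial(V_g,\mathrm{SO}(d))$. After tensoring with $\mathbb R$, the last groups are built from their value at $g=0$ and finitely many copies of $H_n(V_g)$.

By Lemma 5.1, the module $\mathbb S_\lambda(H_n(V_g))$ is absolutely irreducible for large $g$. A subsequence of modules in a sum of copies of it therefore corresponds to an increasing sequence of subspaces of the multiplicity space. In the long exact sequence these subspaces have bounded dimension or bounded codimension, so they are eventually constant. Hence $\pi_q(F_g)\otimes\mathbb R$ is polynomial.

The five lemma, modulo modules without trivial composition factors, gives the second statement for homotopy groups.

Finally, $V_g$ is the product of a manifold with an interval, so $F_g$ is a connected H-space. Its homology has a natural filtration with associated graded $\mathrm{Sym}(\pi_*(F_g)\otimes\mathbb R)$. Both statements follow. ∎

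### 5.2 The cohomology of the base

The spaces $X_\infty$ and $Y_\infty$ have trivial real cohomology, by (K1) and (LF). Choose the forms $\sigma_j$ on $X_\infty$.

The real stabiliser of $L$ is homotopy equivalent to $\mathrm{GL}_g(\mathbb R)$, and flat bundles have trivial real Pontryagin classes. So $x_j=d\tau_j$ on $B\Pi_\infty$, and $\sigma_j-\tau_j$ is a closed form on $B_\infty$.

Let $\Lambda_y$ be the exterior algebra on the following closed forms $y$: the forms $\sigma_j-\tau_j$ of degree greater than 1, and representatives of the Borel classes of $\mathrm{GL}_\infty(\mathbb Z)$.

We use three further kinds of class on $B_g$:

- the identity $\iota\in H^0(B_g;L\otimes L^\vee)$;
- the obstruction $\nu\in H^1(B_g;\mathfrak n)\subset H^1(B_g;L\otimes L)$ to a flat Lagrangian complement of $L$;
- the classes $\kappa_R$, with coefficients projected to $(L^\vee)^{\otimes R}$.

**Proposition 5.4.** *Stably, $H^*(B_g;L^{\otimes I}\otimes(L^\vee)^{\otimes S})$ is a free $\Lambda_y$-module. A basis is given by the products of classes*
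$$\nu_{ij}\ \ (i,j\in I),\qquad\iota_{is}\ \ (i\in I,\ s\in S),\qquad\kappa_R\ \ (R\subset S,\ |R|\ge3)$$
*which use each element of $I\sqcup S$ exactly once.*

*Proof.* The fibre $T'$ of $B_g\to B\Pi_g$ is a connected cover of $T_g$. We first show that $\pi_1T'$ is finite.

By Proposition 4.2, $H^1(T_g)$ is zero for even $n$ and is spanned by one class $\sigma$ for odd $n$. So the nilpotent group $\pi_1T_g$ is finite or finite-by-$\mathbb Z$. In the second case $\sigma-\tau$ is exact on $Y_g$. Since $\pi_1Y_g\to\pi_1B_g$ is onto, it is exact on $B_g$, and $\sigma$ vanishes on $\pi_1T'$. So $\pi_1T'$ is finite in both cases.

By nilpotence and Proposition 4.2, we have stably
$$H^*(T')=H^*(\mathcal C(H))\otimes\Lambda(\sigma_j:\deg\sigma_j>1).$$

Use the Serre spectral sequence of $B_g\to B\Pi_g$, and the Hochschild–Serre spectral sequence of $\Pi_g\to\mathrm{GL}_g(\mathbb Z)$. By Lemma 5.1 the kernel of the latter map is a lattice in $\mathfrak n$. Its cohomology with algebraic coefficients is therefore the Lie algebra cohomology of $\mathfrak n$. By (B), the iterated $E_2$-term is stably
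$$\Lambda_y\otimes H^*\big(\mathfrak n;\,H^*(\mathcal C(H))\otimes L^{\otimes I}\otimes(L^\vee)^{\otimes S}\big)^{\mathrm{GL}(L)}.$$
The isometry group of $H$ is reductive, so $\mathcal C(H)$ is equivariantly quasi-isomorphic to its cohomology. The second factor is thus the cohomology of
$$\big[\Lambda^*\mathfrak n^\vee\otimes\mathcal C(H)\otimes L^{\otimes I}\otimes(L^\vee)^{\otimes S}\big]^{\mathrm{GL}(L)}.$$

Split $H=L\oplus L^\vee$ and fix a vertex set $U$. The invariants have a basis of monomials in the following elements:

- the edges $e_{uv}$, for $u,v\in U$;
- the contraction $\theta_{uv}$ of an $L$ at $u\in U\sqcup I$ with an $L^\vee$ at $v\in U$;
- the contraction $\nu_{uv}=-\nu_{vu}$ of $\mathfrak n^\vee$ with copies of $L$ at $u,v\in U\sqcup I$;
- the contraction $\iota_{us}$, for $u\in U\sqcup I$ and $s\in S$.

Filter by the number of vertices. The associated graded differential preserves valences, and is given by
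$$e_{uv}\mapsto\theta_{uv}+\theta_{vu},\qquad\theta_{uv}\mapsto\nu_{uv}.$$

For distinct $u,v\in U$, the span of $e_{uv},\theta_{uv},\theta_{vu},\nu_{uv}$ is acyclic. So is the span of $e_{uu},\theta_{uu}$. For $i\in I$ and $v\in U$, so is the span of $\theta_{iv},\nu_{iv}$.

What remains are the monomials in the $\nu_{ij}$ with $i,j\in I$ and the $\iota_{us}$. These are cocycles for the whole differential. A vertex joined to the slots in $R\subset S$ represents $\kappa_R$.

The iterated $E_2$-term therefore has the stated basis. Each basis element is represented by a class on $B_g$, so both spectral sequences degenerate. ∎

**Proposition 5.5.** *Stably, $H^*(Y_g;(L^\vee)^{\otimes S})$ is $\mathbb R$ for $S=\varnothing$ and is zero otherwise.*

*Proof.* Apply (LF) with $K=K(\mathbb Z^s,n+1)$. The moduli space then fibres over $Y_g$, with fibre a torus having homology $\Lambda^*(L\otimes\mathbb R^s)$. Multiplication by 2 on $K$ acts on $\Lambda^q$ by $2^q$, so the Serre spectral sequence degenerates. Since $L^{\otimes s}$ is a summand of $\Lambda^s(L\otimes\mathbb R^s)$, we obtain $\mathrm{colim}_g\,H_*(Y_g;L^{\otimes s})=0$ for $s>0$. For $s=0$ the colimit is $\mathbb R$.

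It remains to prove stability in $g$. The bases in Proposition 5.4 are compatible with stabilisation. Hence the groups $H^p(B_g;\mathbb S_\lambda(L)\otimes(L^\vee)^{\otimes S})$ stabilise. By Corollary 5.3, so do the groups $H^p(B_g;H^q(F_g)\otimes(L^\vee)^{\otimes S})$. The Serre spectral sequence of $Y_g\to B_g$ finishes the proof. ∎

## 6. Odd dimensions

### 6.1 A propagator with a cylindrical end

Let $Z=[-1,\infty)\times D^{2n}\subset\mathbb R\times\mathbb R^{2n}$. Replace $[-1,0]\times D^{2n}$ by $V_g$, and replace $[0,\infty)\times D^{2n}$ by $[0,\infty)\times W_{g,1}$. Doing this in the universal family gives a bundle $E\to Y_g$.

Let $E^\partial\to B_g$ be the universal bundle with fibre $W_{g,1}\cup(\mathbb R^{2n}\setminus D^{2n})$. Then $E$ contains the pullback of $[0,\infty)\times E^\partial$. Extend the framing over the complement of $Z$, so that it is a product on this cylinder.

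Choose $c:E\to\mathbb R^d$ which is the identity outside $Z$ and maps $V_g$ into $[-1,0]\times D^{2n}$. On the cylinder we take $c=\mathrm{id}\times c^\partial$, with $c^\partial(W_{g,1})\subset D^{2n}$. Put $t=c_{\rm h}$.

Correct $P^e$ for the framing outside $Z$, by a correction which is translation-invariant on the cylinder. Here and below, *translation-invariant* means pulled back from the quotient by translations. A correction chosen on the cylinder extends: the obstruction lies in the antipodally anti-invariant part of the relative $H^{d-1}$ of the sphere bundle, which is a relative $H^0$ and so is zero.

Choose the forms $a(h)$, $h\in H$, on $E^\partial$, supported in $W_{g,1}$. For $h\in L$, extend them from the cylinder to closed forms on $E$ supported over $Z$. This is possible because $H^*(V_g,\partial V_g)$ vanishes below degree $n+1$, so the only obstruction is fibrewise, and it vanishes by the definition of $L$.

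Choose a smooth Lagrangian complement of $L$ over $B_g$. Let $l_i$ be a local flat basis of $L$, and let $l_i'$ be the dual basis of the complement. Put
$$\theta(x,y)=\sum_ia(l_i)(x)\,a(l'_i)(y).$$
This is defined whenever $y$ lies in the cylinder.

The form $\nu=\nabla\big(\sum_i l_i\otimes l_i'\big)$ is a closed $L\otimes L$-valued 1-form representing the class $\nu$. The form $\Delta=d\theta$ is the contraction of $\nu$ with $a(x)a(y)$. Since it involves only $a|_L$, it is defined on all of $E\times_{Y_g}E$.

On the cylinder, $\theta(x,y)+\theta(y,x)$ is closed and represents the diagonal class of $W_{g,1}$ up to sign. In particular $\Delta(y,x)=-\Delta(x,y)$.

**Lemma 6.1.** *After fixing the overall sign of the $l_i'$, the following exist.*

*(a) A translation-invariant propagator $P^{\rm cyl}$ for $\Delta$ on $\mathbb R\times E^\partial\to B_g$, standard outside $\mathbb R\times D^{2n}$, with $P^{\rm cyl}(x,y)=\theta(x,y)$ when $t(y)\ge t(x)+1$.*

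*(b) A propagator $P$ for $\Delta$ on $E$, standard outside $Z$, with the following values when $t(y)\ge2$: it equals $P^{\rm cyl}(x,y)$ if $t(x)\ge0$, and it equals $\theta(x,y)$ if $t(y)\ge t(x)+1$.*

*Proof.* The prescriptions are compatible, by (P1) and the supports of the forms $a$.

For (a), apply the proof of Lemma 3.2 on the quotient $\mathbb R\times E^\partial\times_{B_g}E^\partial$. The relative cohomology of the fibre is that of $(W_{g,1},\partial)^2\times([-1,1],\partial)$. It vanishes below degree $d$ and is $H\otimes H$ in degree $d$.

Evaluate the obstruction on the product of two $n$-cycles with $[-1,1]$. By Stokes' theorem, the result is the integral of $\theta(x,y)+\theta(y,x)$ over the product of the cycles, plus or minus their intersection number. This is zero for one choice of sign.

For (b), the relative cohomology of the fibre is that of $(V_g,\partial V_g)^2$. It vanishes below degree $d+1$, so Lemma 3.2 applies with no obstruction. ∎

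### 6.2 The twisted complex

On $\Omega(B_g;C_d(L))$, let $d_0$ be the sum of $\nabla$ and the derivation $e_{uv}\mapsto\nu_{uv}$. This derivation cuts an edge and labels the two new legs by $\nu$. Then $d_0^2=0$ and $d\omega_\Gamma=\omega_{d_0\Gamma}$.

For a non-empty subset $O\subset U$, let $K_O=(\mathbb R\times E^\partial)[O]/\mathbb R$. For a graph $\Gamma$ on $U$, define a form $s_O\Gamma$ on $K_O$, with values in graphs on $U\setminus O$, by these substitutions:

- edges inside $O$ become $P^{\rm cyl}$, and legs at $O$ become forms $a$;
- an edge $e_{uv}$ with $u\notin O$ and $v\in O$ becomes $\sum_i l_i^{(u)}\,a(l'_i)(x_v)$;
- all other edges and legs are kept.

This substitution preserves valences on $U\setminus O$, and it is a chain map for $d_0$. Put
$$J\Gamma=\sum_{O\ne\varnothing}\int_{K_O}s_O\Gamma,\qquad D=d_0+\delta+J.$$
We orient $K_O\times E[U\setminus O]$ as the face of $E[U]$ on which the points of $O$ escape to $t=+\infty$. The term indexed by $O$ has form degree at least $(n-1)|O|+1\ge3$.

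**Lemma 6.2.** *The integrals defining $J$ and $\Phi$ converge, $D^2=0$, and*
$$\Phi:\big(\Omega(B_g;C_d(L)),D\big)\longrightarrow\Omega(Y_g)$$
*is an $\Omega(B_g)$-linear chain map.*

*Proof.* By Lemma 3.3, the vertical coordinates are bounded on the support of $\omega_\Gamma$, and $t$ is bounded below there.

Call a maximal interval in $[2,\infty)$ a *gap* of a configuration if it has length greater than 1, contains no value $t(x_u)$, and lies below some such value. By Lemma 6.1, contraction with the vector field that translates all points above a gap annihilates $\omega_\Gamma$. So the component of top fibre degree vanishes on configurations with a gap, and therefore has compact support. The same argument applies to $K_O$, with gaps taken between two of the points.

Apply Stokes' theorem to the part of $E[U]$ on which $\max_u t(x_u)\le\rho$, for large $\rho$. The interior gives $\Phi(d_0\Gamma)$. The collision faces give $\Phi(\delta\Gamma)$, by Lemma 3.1.

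On the face $\max_u t(x_u)=\rho$, every configuration has a gap. If it has two, translating the points between them is tangent to the face and annihilates the form. So only configurations with exactly one gap contribute.

Let $O$ be the set of points above that gap. These configurations form an open subset of $K_O\times E[U\setminus O]$, on which $\omega_\Gamma$ is the form obtained from $s_O\Gamma$. For large $\rho$ this subset contains the support of the top fibre component of that form. So the face contributes $\Phi(J\Gamma)$, and $d\Phi=\Phi D$.

To prove $D^2=0$, write a generator as $\Gamma\otimes[E[U]]$. Interpret $\Gamma\otimes[K_O\times E[U\setminus O]]$ as $(\int_{K_O}s_O\Gamma)\otimes[E[U\setminus O]]$, and interpret collision faces as in Lemma 3.1. The definition of $D$ then reads
$$D(\Gamma\otimes\xi)=d_0\Gamma\otimes\xi\pm\Gamma\otimes\partial\xi\tag{6.1}$$
for $\xi=[E[U]]$, with the Koszul sign.

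Apply the preceding Stokes argument to $K_O$, truncating the difference between the largest and smallest $t$-coordinates. The faces that contribute are the collision faces and the products $K_{O_1}\times K_{O_2}$, with $O=O_1\sqcup O_2$ and $O_1$ above $O_2$. On such a product $P^{\rm cyl}$ equals $\theta$ between the two parts, so $s_O$ restricts to $s_{O_2}s_{O_1}$.

Hence (6.1) also holds when $\xi$ is a face of $E[U]$. Each face of codimension two occurs twice in $\partial\partial[E[U]]$, with opposite orientations and the same integrand. Together with $d_0^2=0$, this gives $D^2=0$. ∎

**Lemma 6.3.** *Stably, the cohomology of $\big(\Omega(B_g;C_d(L)\otimes(L^\vee)^{\otimes S}),D\big)$ is $\Lambda_y$ for $S=\varnothing$ and is zero otherwise.*

*Proof.* Filter by the number of vertices. The associated graded differential is $d_0$. To compute its cohomology, filter again by the number of edges. Both filtrations are finite in each degree.

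By Proposition 5.4, the cohomology for $\nabla$ is the free $\Lambda_y$-module on the monomials in $e_{uv}$, $\nu_{uv}$, $\iota_{us}$ and $\kappa_R$, modulo permutations of the vertices. Each slot is used once and each vertex has valence at least 3. By symmetry $e_{uu}=\nu_{uu}=0$.

The next differential is the Koszul differential $e_{uv}\mapsto\nu_{uv}$. It leaves the monomials in $\iota_{us}$ and $\kappa_R$, which are $d_0$-cocycles.

Such a monomial is a partition of $S$ into parts of size at least 3, in which each part $R$ carries either a vertex or the class $\kappa_R$. Now consider the part of $D$ which lowers the number of vertices by one. The operator $\delta$ vanishes on these monomials, as they have no edges. Since $K_O=E^\partial$ when $|O|=1$, the operator $J$ replaces a vertex joined to $R$ by $\pm\kappa_R$.

For each partition we thus obtain a tensor product of acyclic two-term complexes, one for each part. Only the empty partition survives. ∎

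Each generator $y$ of $\Lambda_y$ is exact on $Y_\infty$. Choose forms $z$ with $dz=y$. In degree $k>0$ there are $[\,4\mid k+d+1\,]+[\,4\mid k\,]$ of them, and they restrict to closed forms on $F_g$.

**Proposition 6.4.** *Stably, $\Phi$ and the forms $z$ give an isomorphism of algebras*
$$H^*(C_d(L),\delta)\otimes\mathbb R[z]\longrightarrow H^*(F_g).$$

*Proof.* Adjoin polynomial generators $z$ with $Dz=y$ to the complex of Lemma 6.2, and extend $\Phi$ to them. By Lemma 6.3 and Proposition 5.5, the resulting map to $\Omega(Y_g)$ is stably a quasi-isomorphism with coefficients in each $(L^\vee)^{\otimes S}$.

The local system $H^q(F_g)$ has a finite filtration whose quotients are sums of modules $\mathbb S_\lambda(L)$, with $|\lambda|$ bounded independently of $g$, by Corollary 5.3. The same holds for the fibre cohomology of the source, filtered by the number of legs.

Any non-zero subquotient of either therefore contains some $\mathbb S_\lambda(L)$, and has non-zero invariants after tensoring with $(L^\vee)^{\otimes|\lambda|}$. Now apply Lemma 2.1. Multiplicativity is Fubini's theorem. ∎

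## 7. Proofs of the main theorems

Kontsevich's classes are defined as follows [Ko], [Wa]. Extend a framed disc bundle trivially to an $\mathbb R^d$-bundle. Choose a closed propagator with $\eta=0$ which is asymptotic at infinity to $P^{\rm st}$, the pullback of $\alpha$ along the direction of $x-y$. Then integrate the forms $\omega_\Gamma$.

**Lemma 7.1.** *On $\mathfrak B_d$, viewed as $T_\varnothing$ or as $F_0\subset F_g$, the classes given by $\Phi$ are Kontsevich's classes for graphs without legs, and are zero for graphs with legs.*

*Proof.* The classes do not depend on the choice of $c$, $a$ and $P$ in the region where these are not prescribed, because any two choices extend over $\mathfrak B_d\times[0,1]$.

Let $M$ be the fibre over the base point, with propagator $P_M$. Choose a unit coordinate ball in that region. We may assume that on this ball the framing is Euclidean and $a=0$. After adding an exact form, we may also assume that $P_M=P^{\rm st}$ there. By shrinking, we may take the bundle to be trivial outside the ball of radius $\varepsilon$.

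Put $|y|=1$ for $y$ outside the unit ball. Choose a smooth function $\lambda(x,y)\in[0,1]$ such that:

- $\lambda=1$ unless $|y|\ge2\max(|x|,\varepsilon)$;
- $\lambda=0$ if $|y|\ge4\max(|x|,\varepsilon)$;
- $\lambda$ is independent of $y$ outside the unit ball.

Pull back $P_M$ along $(x,y)\mapsto(\lambda(x,y)x,\ \lambda(y,x)y)$, and modify $c$ correspondingly. Where $\lambda(x,y)=0$, the new form is independent of $x$. It therefore defines a propagator on the bundle, except on the pairs inside the $5\varepsilon$-ball. Extend it there by Lemma 3.2. The resulting $\eta$ is closed of degree $d-1$ and has fibrewise compact support in a ball. So it is exact, and we can arrange that it vanishes in the ball.

Take $\varepsilon$ small in terms of the number of vertices. If some vertex has $|x_u|\ge1/2$, then there is $s\ge\varepsilon$ such that no vertex has $s\le|x|\le4s$ and the set $O$ of vertices beyond this shell is non-empty. The factor of $\omega_\Gamma$ from the edges and legs meeting $O$ is pulled back from $M[O]$. It vanishes by the degree count of Lemma 3.3.

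So $\omega_\Gamma$ is supported in the unit ball. It is zero if $\Gamma$ has a leg, and otherwise it does not depend on $M$ or $P_M$. Taking $M=\mathbb R^d$ and $P_M=P^{\rm st}$ gives Kontsevich's form. ∎

*Proof of Theorem B.* For even $d$, combine Proposition 4.3 with Lemma 7.1. There is a class $\sigma_j$ in degree $k$ exactly when $4\mid k+d+1$.

Let $d$ be odd. By Corollary 5.3, for large $g$ the restriction $H^q(F_g)\to H^q(F_0)$ is onto, and its kernel has no trivial composition factor. Identify $H^*(F_g)$ by Proposition 6.4. The graphs with legs span a submodule with trivial quotient $H^*(C_d(0))\otimes\mathbb R[z]$, and by Lemma 7.1 they restrict to zero. Hence
$$H^*(\mathfrak B_d)\cong H^*(C_d(0))\otimes\mathbb R[z].$$
This is the free graded-commutative algebra on Kontsevich's classes and the classes $z$. Since $\mathfrak B_d$ is a connected H-space, its real homotopy groups are dual to the span of these generators. ∎

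*Proof of Theorem A and Corollary C.* Smoothing theory [KS, Essay V] gives
$$B\mathrm{Diff}_\partial(D^d)\simeq\Omega^d_0\big(\mathrm{Top}(d)/\mathrm O(d)\big),\qquad\mathfrak B_d\simeq\Omega_0^d\,\mathrm{Top}(d),$$
and shows that $\pi_i(\mathrm{Top}(d)/\mathrm O(d))$ is finite for $i\le d+1$. This proves Theorem A for $k=1$ and Corollary C for $j\le d+2$. For $j\ge d+3$, Corollary C is Theorem B with $k=j-d-1$.

The Euler class and the rational Pontryagin classes are defined for topological bundles. So $B\mathrm O(d)\to B\mathrm{Top}(d)$ is injective on rational homotopy groups, and $\pi_k(B\mathrm{Diff}_\partial(D^d))\otimes\mathbb Q$ is its cokernel in degree $k+d+1$. For $k\geq1$, the group $\pi_{k+d+1}(B\mathrm O(d))\otimes\mathbb Q$ has dimension $[\,k<d-1,\ 4\mid k+d+1\,]$. Subtracting this gives Theorem A. ∎

## References

[Be] A. Berglund, *Rational models for automorphisms of fiber bundles*, Doc. Math. 25 (2020).

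[Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974); part II in *Manifolds and Lie groups*, Birkhäuser (1981).

[BP] B. Botvinnik, N. Perlmutter, *Stable moduli spaces of high-dimensional handlebodies*, J. Topol. 10 (2017).

[BW] B. Botvinnik, T. Watanabe, *Brunnian links and Kontsevich graph complex I*, arXiv:2601.08200.

[Br] F. Brown, *Mixed Tate motives over $\mathbb Z$*, Ann. of Math. 175 (2012).

[CW] R. Campos, T. Willwacher, *A model for configuration spaces of points*, Algebr. Geom. Topol. 23 (2023).

[CGP] M. Chan, S. Galatius, S. Payne, *Tropical curves, graph complexes, and top weight cohomology of $\mathcal M_g$*, J. Amer. Math. Soc. 34 (2021).

[FH] F. T. Farrell, W. C. Hsiang, *On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds*, Proc. Sympos. Pure Math. 32 (1978).

[FNW] M. Felder, F. Naef, T. Willwacher, *Stable cohomology of graph complexes*, Selecta Math. 29 (2023).

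[GRW] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds*, I: J. Amer. Math. Soc. 31 (2018); II: Ann. of Math. 186 (2017).

[GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).

[Ha] A. Haefliger, *Plongements différentiables de variétés dans variétés*, Comment. Math. Helv. 36 (1961).

[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Studies 88 (1977).

[Ko] M. Kontsevich, *Feynman diagrams and low-dimensional topology*, First European Congress of Mathematics, Vol. II (1994).

[KK] M. Krannich, A. Kupers, *Pontryagin–Weiss classes and a rational decomposition of spaces of homeomorphisms*, arXiv:2504.20265.

[KrRW] M. Krannich, O. Randal-Williams, *Diffeomorphisms of discs and the second Weiss derivative of $B\mathrm{Top}(-)$*, arXiv:2109.03500.

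[KT] G. Kuperberg, D. Thurston, *Perturbative 3-manifold invariants by cut-and-paste topology*, arXiv:math/9912167.

[KRW1] A. Kupers, O. Randal-Williams, *On the cohomology of Torelli groups*, Forum Math. Pi 8 (2020).

[KRW2] A. Kupers, O. Randal-Williams, *The cohomology of Torelli groups is algebraic*, Forum Math. Sigma 8 (2020).

[KRW3] A. Kupers, O. Randal-Williams, *Framings on $W_{g,1}$*, Q. J. Math. 72 (2021).

[KRW4] A. Kupers, O. Randal-Williams, *On diffeomorphisms of even-dimensional discs*, J. Amer. Math. Soc. 38 (2025).

[LF] J. Lobo Fernandes, *Stable moduli spaces of odd-dimensional manifold triads*, arXiv:2510.17986.

[RW] O. Randal-Williams, *Diffeomorphisms of discs*, Proc. ICM 2022, arXiv:2201.02380.

[Wa] T. Watanabe, *On Kontsevich's characteristic classes for higher-dimensional sphere bundles II*, J. Topol. 2 (2009); *Some exotic nontrivial elements of the rational homotopy groups of $\mathrm{Diff}(S^4)$*, arXiv:1812.02448, and its addendum.

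[We] M. Weiss, *Rational Pontryagin classes of Euclidean fiber bundles*, Geom. Topol. 25 (2021).

[Wi] T. Willwacher, *M. Kontsevich's graph complex and the Grothendieck–Teichmüller Lie algebra*, Invent. Math. 200 (2015).
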